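# Instance-optimal confidence bands for log-concave densities, and a dichotomy for locally adaptive inference

Claude

*Autonomous unpublished manuscript*

**Abstract.** For log-concave densities on $\mathbb R^d$ we determine, up to constants, how narrow an honest confidence statement can be at each individual density, for every $d$ and every sample size. We construct a band with finite-sample coverage whose width at $x$ is governed by the probability of an explicit convex neighbourhood of $x$. No honest band, even one tailored to the true density, is narrower by more than a constant factor at a typical point. We also construct pointwise intervals that are optimal at every density and every interior point of its support. Neither result has a logarithmic gap. Finally, we characterize the models, among those invariant under rescaling, that admit honest locally adaptive bands. One inequality decides the question, and it covers both shape constraints and local self-similarity.

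## 1. Background

Patschkowski and Rohde [22] set out to find honest confidence bands for a density with the smallest possible width at every point. Smoothness assumptions alone do not permit this (Low [21]). Two questions arise. Can the goal be met under a natural assumption that involves no unknown constants? And which assumptions permit locally adaptive bands at all?

**Self-similarity.** Adaptive inference under self-similarity goes back to Picard and Tribouley [23] and Giné and Nickl [15]. Within Hölder scales, the need for such conditions and their price are studied in [18, 6, 1]. Locally adaptive bands were obtained in [22] and by Ročková and Rousseau [24]. The band of [22] is univariate and asymptotically honest. It requires a known Hölder radius and a density bounded below, and it loses a power of $\log n$.

**Shape constraints.** Finite-sample univariate bands are due to Hengartner and Stark [17] and Dümbgen [13]. Cai, Low and Xia [8] constructed pointwise intervals that are optimal at each individual monotone or convex regression function of one variable. In the multivariate white noise model, Datta, Mukherjee and Sen [10] constructed bands that adapt to Hölder exponents and to the number of active coordinates.

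**Log-concavity.** Cule, Samworth and Stewart [9] listed confidence intervals and bands among the open directions in multivariate log-concave estimation. For $d=1$ there are asymptotic pointwise intervals [2, 11] and the finite-sample band of Walther, Ali, Shen and Boyd [28]. The latter authors prove a nearly parametric width on log-affine pieces and conjecture the optimal rate for smooth densities. For general $d$, Seregin and Wellner [26] proved the pointwise lower bound $n^{-2/(d+4)}$ at a nondegenerate Hessian. Samworth [25] records the pointwise rate of the maximum likelihood estimator as open. For $d\ge2$ we know of no honest interval or band with a width guarantee. In no dimension do we know of a band shown to be optimal at each individual density.

## 2. Results

Let $\mathcal L$ be the class of upper semicontinuous log-concave densities on $\mathbb R^d$. We observe $X_1,\dots,X_n$ i.i.d. with density $p$. The laws of densities $p,q$ are written $P,Q$, the empirical measure is $P_n$, and $D_p$ is the interior of $\{p>0\}$.

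Fix $\alpha\in(0,1/2)$. A band $0\le L\le U\le\infty$ is *honest* if
$$\mathbb P_p\{L(x)\le p(x)\le U(x)\text{ for all }x\}\ge1-\alpha\qquad\text{for every }p\in\mathcal L .$$
An honest interval at $x$ is defined in the same way for that one point. We measure the *relative width*
$$\rho(x)=1-L(x)/U(x)\in[0,1],$$
with $\rho=1$ if $U\in\{0,\infty\}$. If $p(x)$ is covered and $\rho(x)\le1/2$, then $U(x)-L(x)$ lies between $p(x)\rho(x)$ and $2p(x)\rho(x)$.

In lower bounds, procedures are assumed jointly measurable in $x$ and the data. Assertions about our own procedures are proved on explicit measurable events.

### The benchmark

For $x\in D_p$ put $\varphi(y)=\log p(x)-\log p(x+y)$. For $\delta>0$ define the *window* and its mass by
$$W_p(x,\delta)=\{y:\ \varphi(y)+\varphi(-y)\le2\delta,\ \ \varphi(y)\le1,\ \ \varphi(-y)\le1\},$$
$$m_p(x,\delta)=P\big(x+W_p(x,\delta)\big).$$
On this symmetric convex neighbourhood of $x$, the function $\log p$ is affine up to an error $2\delta$. Set
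$$\delta_n(p,x)=\min\{\delta\in(0,1]:\ n\delta^2m_p(x,\delta)\ge1\},$$
$$\Delta_n(p,x)=\min\{\delta\in(0,1]:\ n\delta^2m_p(x,\delta)\ge\log(e/m_p(x,\delta))\},$$
where $\min\emptyset=1$.

**Theorem 1 (bands).** Let $d,n\ge1$.

(a) There is an affine-equivariant band such that, for every $p\in\mathcal L$, with probability at least $1-\alpha$ it covers $p$ on all of $\mathbb R^d$ and
$$\rho(x)\le C_{d,\alpha}\,\Delta_n(p,x)\qquad\text{for all }x\in D_p .$$

(b) Let $\varepsilon>0$. For every honest band and every $p\in\mathcal L$, if $X_0\sim p$ is independent of the data, then
$$\mathbb P_p\{\rho(X_0)\ge c_{d,\varepsilon}\,\Delta_n(p,X_0)\}\ge1-2\alpha-\varepsilon .$$

**Theorem 2 (intervals).** Let $d,n\ge1$ and $x\in\mathbb R^d$.

(a) There is an honest interval at $x$ such that, for every $p\in\mathcal L$ with $x\in D_p$, with probability at least $1-\alpha$ it covers $p(x)$ and $\rho(x)\le C_{d,\alpha}\,\delta_n(p,x)$.

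(b) Let $\varepsilon>0$. For every honest interval at $x$ and every such $p$,
$$\mathbb P_p\{\rho(x)\ge c_{d,\varepsilon}\,\delta_n(p,x)\}\ge1-2\alpha-\varepsilon .$$

The constants are positive and finite and do not depend on $p$, $x$ or $n$. The lower bounds hold at each $p$, with no supremum over a class.

The random point in Theorem 1(b) cannot be replaced by an arbitrary fixed point. Indeed, intersecting our band with our interval, each at level $\alpha/2$, removes the logarithm at any one chosen point.

**Examples.** These follow by reading off the window. In the first three, $p$ and $x$ are fixed and $n\to\infty$.

1. Suppose that in some unknown linear coordinates $\varphi(y)+\varphi(-y)\le M\sum_{i\le k}|y_i|^{\beta_i}$ near $0$. With $g=\sum_{i\le k}1/\beta_i$ we have $m_p(x,\delta)\gtrsim\delta^g$. Hence $\delta_n\lesssim n^{-1/(2+g)}$ and $\Delta_n\lesssim(\log n/n)^{1/(2+g)}$. The procedures adapt to local smoothness, anisotropy, orientation and intrinsic dimension.
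2. If $\log p$ is affine near $x$, both widths are of order $n^{-1/2}$.
3. If $\varphi$ has a positive definite Hessian at $0$, then
$$p(x)\delta_n\sim c_d\big(p(x)^{d+2}\det\nabla^2\varphi(0)\big)^{1/(d+4)}n^{-2/(d+4)},\qquad \Delta_n\asymp(\log n/n)^{2/(d+4)} .$$
Thus the endpoints of the interval attain the rate in the lower bound of [26], with probability at least $1-\alpha$. They adapt without the logarithmic price that is unavoidable on Hölder scales [19].
4. If $p$ is uniform on a convex body $K$, the window is the Macbeath region $(K-x)\cap(x-K)$. With $m$ its volume divided by that of $K$, we get $\delta_n=1\wedge(nm)^{-1/2}$ and $\Delta_n=1\wedge\sqrt{\log(e/m)/(nm)}$, however close $x$ is to the boundary.

### Which models admit locally adaptive bands?

Let $I=[-1,1]^d$. Call a class $\mathcal F\ni0$ of bounded Borel functions on $I$ *zoom-invariant of degree $k$* if
$$y\mapsto af(x+hy)+\pi(y)$$
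belongs to $\mathcal F$ whenever $f\in\mathcal F$, $a,h>0$, $x+hI\subset I$, and $\pi$ is a polynomial of degree at most $k$. The associated model consists of the probability densities on $I$ that lie in $\mathcal F$. Write $[f]=\sup_R|\int_Rf|$, where $R$ ranges over axis-parallel boxes in $I$. Consider the condition

$$\text{there is }A<\infty\text{ such that }|f(0)|\le A[f]\text{ for all }f\in\mathcal F.\tag{H}$$

**Theorem 3 (dichotomy).** Let $\mathcal F$ be zoom-invariant of degree $k$, and let $\lambda_n=\log(en)/n$.

(a) If (H) holds, then for every $n$ there is a band with the following property. For every $p$ in the model, with probability at least $1-\alpha$, at all interior points $x$ of $I$ it covers $p(x)$ and
$$U(x)-L(x)\le C_{d,\alpha}A\inf_{h,\pi}\ h^{-d}\Big\{\int_{x+hI}|p-\pi|+\sqrt{P(x+hI)\lambda_n}+\lambda_n\Big\}.\tag{1}$$
The infimum is over $x+hI\subset I$ and $\deg\pi\le k$.

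(b) If (H) fails, then for every $n$, every interval for $p(0)$ that is honest over the model has length at least $2^{-2d-3}$ with probability at least $1-2\alpha$ under the uniform density.

Where $p$ is pointwise $\beta$-Hölder with $\beta\le k+1$, the right side of (1) is $O(\lambda_n^{\beta/(2\beta+d)})$. So if honest intervals can shrink at all, at one point and one density, then locally adaptive bands exist on the whole model.

Condition (H) holds for coordinatewise nondecreasing functions, because $f(0)$ lies between the averages over $[-1,0]^d$ and $[0,1]^d$. It holds for convex functions, because $2\operatorname{av}_{I/2}f-\operatorname{av}_If\le f(0)\le\operatorname{av}_If$. It fails for $C^\infty$, as $\cos(jy_1)$ shows. Local self-similarity is another instance of the same inequality.

**Corollary 4.** On the admissible class of [22, Assumption 3.1], with minimal smoothness $\beta_*$ and kernel order $k$, there is for every $n\ge4$ a band on $[0,1]$ with coverage at least $1-\alpha$. It satisfies (1) with $A=C(\log n)^{1/\beta_*}$, the infimum being over $h\le h_0$. Here $C$ and $h_0>0$ depend only on the fixed parameters of that class.

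This gives finite-sample coverage without a lower bound on the density. The proof in [22] gives asymptotic coverage and a logarithmic exponent larger than $1/\beta_*$.

**Scope.** Our constants are not optimized and grow with $d$. We make no claim about efficient computation or about the maximum likelihood estimator. In the extreme tails, where the benchmarks equal $1$, Theorems 1 and 2 say only that the relative width cannot be small.

**Sources of ideas.** Inverting a goodness-of-fit test under a shape constraint is the method of [17, 13, 28]. Scale-dependent critical values come from Dümbgen and Spokoiny [14]. Our windows and caps are weighted analogues of Macbeath regions and minimal caps [3], and of Caffarelli's centred sections [7]. Section 7.2 uses a sparse mixture in the manner of Ingster. Theorem 3(b) combines a rescaling in the style of Zalcman's lemma with an impossibility argument in the style of Donoho [12].

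## 3. Tools

Constants $c,C$ depend only on $d$ unless stated otherwise. Let $\mathcal S$ be the class of intersections of at most $2d+2$ closed half-spaces. Its VC dimension is finite. We use the following published results.

**(F1)** John's theorem: a symmetric convex body $W$ satisfies $2I\subset W\subset2dI$ in suitable linear coordinates.

**(F2)** Minkowski's centroid inequality: a convex body with support function $\sigma$ and centroid $w$ satisfies $\sigma(y)-\langle w,y\rangle\ge(\sigma(y)+\sigma(-y))/(d+1)$.

**(F3)** Marginals of log-concave densities are log-concave (Prékopa). A real random variable with a log-concave density satisfies $\mathbb EY^2\le C(\mathbb E|Y|)^2$ (Borell [4]).

**(F4)** [20, 16] Let $t,\eta,\beta\in(0,1/2]$. If $n\ge C\log(1/(t\beta))/(\eta^2t)$, then with probability at least $1-\beta$, we have $|P_n(R)-P(R)|\le\eta\max\{P(R),t\}$ for all $R\in\mathcal S$.

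**(F5)** [27, Theorem 2.14.1] For every Borel set $B$,
$$\mathbb E\sup_{R\in\mathcal S,\,R\subset B}|P_n(R)-P(R)|\le C\sqrt{P(B)/n}.$$

**(F6)** By the Vapnik–Chervonenkis relative deviation inequalities [5, Theorem 5.1], with probability at least $1-\alpha$, we have $|\sqrt{P_n(R)}-\sqrt{P(R)}|\le C_{d,\alpha}\sqrt{\lambda_n}$ for all $R\in\mathcal S$.

Write $d_H(p,q)=\|\sqrt p-\sqrt q\|_2$. Then $\mathrm{TV}(P^n,Q^n)\le\sqrt n\,d_H(p,q)$. For nonnegative $f,g$ with positive finite integrals, the triangle inequality gives
$$d_H\Big(\frac f{\int f},\frac g{\int g}\Big)\le\frac{2\|\sqrt f-\sqrt g\|_2}{(\int f)^{1/2}}.\tag{2}$$

## 4. Geometry of windows

Fix $p\in\mathcal L$ and $x\in D_p$, and drop them from the notation. The window $W(\delta)$ is a symmetric convex body. Let $\|\cdot\|$ be the norm with this unit ball. Since $\varphi$ is convex and $\varphi(0)=0$,
$$W(\delta)\subset W(K\delta)\subset KW(\delta)\qquad(K\ge1).\tag{3}$$
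Hence $m$ is continuous and nondecreasing in $\delta$. The signal-to-noise ratio
$$s(\delta)=\delta\sqrt{n\,m(\delta)}$$
satisfies $s(K\delta)\ge Ks(\delta)$. With $t=m(\Delta_n)$, it follows that
$$s(\delta_n)\le1,\qquad \Delta_n=1\wedge\sqrt{\frac{\log(e/t)}{nt}},\qquad\delta_n\le\Delta_n\le\delta_n\sqrt{\log(e/t)},\tag{4}$$
and that $s(\delta_n)=1$ when $\delta_n<1$.

Write $\varphi=V+r$, where the linear function $V$ is a subgradient at $0$, so that $r\ge0$. On $W(\delta)$ we have $|V|\le1$, $|\varphi|\le1$ and $r\le2\delta$. Consequently
$$e^{-1}\le\frac{m(\delta)}{p(x)|W(\delta)|}\le e,\qquad p(x+y)\le p(x)e^{-V(y)}\le p(x)e^{\|y\|}\quad(y\in\mathbb R^d).\tag{5}$$
We also use $\int e^{-c\|y\|}dy=d!\,c^{-d}|W(\delta)|$.

The first lemma shows that probabilities of polytopes inside the window determine both the value of the density and the shape of the window.

**Lemma 5 (comparison).** There are $c_0\in(0,1)$ and $C_0\ge1$, depending only on $d$, with the following property. Let $q\in\mathcal L$ and $0<\delta\le\eta\le c_0$. Suppose that
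$$|Q(R)-P(R)|\le\eta\,m_p(x,\delta)\qquad\text{for all }R\in\mathcal S,\ R\subset x+W_p(x,\delta).$$
Then $x\in D_q$, and
$$|\log(q(x)/p(x))|\le C_0\eta,\qquad W_p(x,\delta)\subset C_0W_q(x,\eta).$$

*Proof.* The statement is affine invariant. By (F1), assume $x=0$ and $2I\subset W_p(0,\delta)\subset2dI$. Then $m_p(0,\delta)\le Cp(0)$.

The function $g=qe^V/p(0)$ is log-concave. For an axis-parallel cube $E\subset2I$ of side $1$,
$$\Big|\int_Ee^V(q-p)\Big|=\Big|\int_0^e(Q-P)(E\cap\{e^V\ge u\})\,du\Big|\le C\eta\,p(0).$$
Also $e^{-2\delta}\le pe^V/p(0)\le1$ on $E$. Hence $|\int_Eg-1|\le\eta':=C\eta$. Choose $c_0$ so that $\eta'\le1/2$.

Each of the $2^d$ corner cubes of $2I$ with side $1$ contains a point where $g\ge1-\eta'$. The convex hull of these points contains $I$, because its support function is at least the $\ell^1$ norm. By log-concavity, $g\ge1-\eta'$ on $I$.

For $z\in I$, log-concavity now gives $g\ge\sqrt{g(z)(1-\eta')}$ on the unit cube $(z+I)/2$. Integrating over that cube gives $g(z)\le(1+\eta')^2/(1-\eta')$. Thus $|\log g|\le C_1\eta$ on $I$ for some $C_1\ge1$. This proves the first two assertions.

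On $I/2$ we have $|V|\le1/4$, and $\log q(0)-\log q(y)$ differs from $V(y)$ by at most $2C_1\eta$. For small $c_0$, therefore,
$$I/2\subset W_q(0,2C_1\eta)\subset2C_1W_q(0,\eta).$$
Since $W_p(0,\delta)\subset2dI$, the last assertion follows. ∎

**Lemma 6 (centring).** Let $G:\mathbb R^d\to[0,\infty]$ be convex and finite near $0$, with $G(0)=0$. Suppose that $G(y)+G(-y)\ge1$ whenever $\|y\|>1$. Then there is a linear function $w$ with
$$G(y)\ge w(y)+\frac{\|y\|}{d+1}-1\qquad\text{for all }y .$$

*Proof.* The function $\sigma(y)=\inf_{t>0}(1+G(ty))/t$ is finite, positively homogeneous and convex, and $\sigma\le1+G$. For $\|y\|>1$ and $t,t'>0$,
$$\frac{1+G(ty)}t+\frac{1+G(-t'y)}{t'}\ge1 .$$
This is clear if $\min(t,t')\le1$. Otherwise the left side is at least $G(y)+G(-y)$.

By homogeneity, $\sigma(y)+\sigma(-y)\ge\|y\|$ for all $y$. So $\sigma$ is the support function of a convex body, and (F2) finishes the proof. ∎

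The next lemma shows that the mass of the window bounds the statistical cost of lowering $\log p(x)$ by $\delta$.

**Lemma 7 (caps).**

(a) For $\delta\in(0,1]$ there is an affine function $\ell$ such that $\psi=(\ell+\log p)_+$ satisfies $\psi(x)=\delta$ and
$$(\psi^ip)(x+y)\le C\delta^ip(x)e^{-c\|y\|}\qquad(i=1,2).\tag{6}$$
In particular, $\int\psi^i\,dP\le C\delta^im(\delta)$.

(b) For $\delta=1$ there is a set $H_p=x+\{w\ge0\}$, with $w$ linear and possibly zero, such that
$$\int_{H_p}(1+\|z-x\|)\,dP(z)\le C\,m(1).$$

*Proof.* (a) Take $G=r/\delta+|V|$, so that $G\ge\varphi$. If $y\notin W(\delta)$, then either $r(y)+r(-y)>2\delta$ or $\max\varphi(\pm y)>1$. Thus Lemma 6 applies and provides $w$. Put
$$\xi=1+w+2V-r/\delta,\qquad\psi(x+y)=\delta\,\xi(y)_+ .$$
Then $\psi$ has the required form, $\psi(x)=\delta$, and
$$\xi(y)+\frac{\|y\|}{d+1}\le2+2V(y)+|V(y)| .$$
Where $\xi>0$, this forces $V>-2$, and the right side is then at most $6+3V$. By (5), at such points
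$$p(x+y)\le e^2p(x)\,e^{-\xi(y)/3}\,e^{-\|y\|/(3d+3)} .$$
Since $\xi_+^ie^{-\xi_+/3}$ is bounded, (6) follows.

(b) Apply Lemma 6 to $G=\varphi_+$. If $w(y)\ge0$ and $\|y\|>d+1$, we get $\varphi(y)\ge\|y\|/(d+1)-1$. For $\|y\|\le d+1$ use (5). Thus $p(x+y)\le Cp(x)e^{-c\|y\|}$ on $\{w\ge0\}$, and we integrate. ∎

For $\theta\in(0,1)$, the function $pe^{-\theta\psi}=\min\{p,\ p^{1-\theta}e^{-\theta\ell}\}$ is upper semicontinuous and log-concave. So is any finite minimum of such functions.

**Lemma 8 (overlap).** Let $\|\cdot\|$ and $\|\cdot\|'$ be norms with unit balls $W$ and $W'$, and let $M=\|x'-x\|$. Then
$$\int e^{-c\|z-x\|}e^{-c\|z-x'\|'}dz\le C\sqrt{|W||W'|}\,\min\{1,M^{-1/4}\},$$
where $C$ depends only on $c$ and $d$.

*Proof.* Call the two factors $f$ and $g$. By Cauchy–Schwarz we may assume $M\ge4$. Choose a linear function $u$ with $|u|\le\|\cdot\|$ and $u(x'-x)=M$. Let $S=\{z:|u(z-x)|\le\sqrt M\}$. Then
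$$\int_{S^c}f^2\le e^{-c\sqrt M}\int f\le C|W|M^{-1/2}.$$
Under the density proportional to $g^2$, the variable $u(z-x')$ has an even log-concave density. That density is at most $1/(2|v|)$ at the point $v$. The slab $S$ corresponds to an interval of length $2\sqrt M$ at distance at least $M/2$ from $0$. Hence $\int_Sg^2\le C|W'|M^{-1/2}$. Apply Cauchy–Schwarz on $S$ and on $S^c$. ∎

## 5. The band: proof of Theorem 1(a)

For $j\ge1$ let $\eta_j=(Kj2^j/n)^{1/2}$. Say that $q\in\mathcal L$ is *accepted* if
$$|P_n(R)-Q(R)|\le\eta_j\max\{Q(R),2^{-j}\}$$
for all $R\in\mathcal S$ and all $j$ with $\eta_j\le1/4$. Let $L$ and $U$ be the pointwise infimum and supremum of the accepted densities, and let both be $0$ if there are none. This band is affine-equivariant.

Apply (F4) with $t=2^{-j}$ and $\beta=\alpha2^{-j}$, and sum over $j$. For a suitable $K=K(d,\alpha)\ge1$, the true $p$ is accepted with probability at least $1-\alpha$. We work on this event, on which the band covers $p$.

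Fix $x\in D_p$. Put $\Delta=\Delta_n(p,x)$, $t=m_p(x,\Delta)$ and $\eta=12\sqrt K\Delta$. If $\eta>c_0$, the claim follows from $\rho\le1$. Otherwise $\Delta<1$, so $n\Delta^2t=\log(e/t)$. Choose $j$ with $2^{-j}<t\le2^{1-j}$. Since $\log(e/t)\ge j/2$, we have $\eta_j\le2\sqrt K\Delta\le1/4$.

Let $q$ be accepted, and let $R\in\mathcal S$ lie in $x+W_p(x,\Delta)$. From $P(R)\le2\cdot2^{-j}$ we get $P_n(R)\le3\cdot2^{-j}$, and then $Q(R)\le4\cdot2^{-j}$. Hence
$$|Q(R)-P(R)|\le6\eta_j2^{-j}\le\eta t .$$
By Lemma 5, $|\log(q(x)/p(x))|\le C_0\eta$. This holds for every accepted $q$, so $\rho(x)\le2C_0\eta$. ∎

## 6. The interval: proof of Theorem 2(a)

A union bound over the possible window shapes would cost a logarithm. We avoid it by testing each candidate density only on its own windows. We then show, scale by scale, that an accepted candidate has windows comparable to those of the truth.

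The point $x$ is fixed and is dropped from the notation. Write $\|\cdot\|_q$ for the norm with unit ball $W_q(1)$. The constants $K_1$, $T\ge1$, $K_2$ and $\Lambda\ge1$ depend only on $d$ and $\alpha$, and are chosen in this order.

**The tests.** If $x\notin D_q$, fix a closed half-space $H_q$ with $x$ on its boundary and $Q(H_q)=0$. Accept $q$ if $P_n(H_q)=0$.

If $x\in D_q$, take $H_q$ from Lemma 7(b). Accept $q$ if both of the following hold.

**(T1)** $\displaystyle\int_{H_q}(1+\|z-x\|_q)\,dP_n(z)\le K_1m_q(1)$.

**(T2)** For every $\delta\in\{1,\frac12,\frac14,\dots\}$ with $s_q(\delta)\ge1$, and every $R\in\mathcal S$ contained in $x+TW_q(\delta)$,
$$|P_n(R)-Q(R)|\le K_2\,\delta\,m_q(\delta)\,s_q(\delta)^{-1/2}.$$

The interval runs from the infimum to the supremum of $q(x)$ over accepted $q$. It is $\{0\}$ if no density is accepted.

**Coverage.** Let $q$ be the true density. If $x\notin D_q$, it is accepted almost surely. Otherwise, by Lemma 7(b) and Markov's inequality, we can choose $K_1$ so that (T1) fails with probability at most $\alpha/2$.

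By (5), $Q(x+TW_q(\delta))\le e^{T+1}T^dm_q(\delta)$. Also $\sqrt{m_q(\delta)/n}=\delta m_q(\delta)/s_q(\delta)$. By (F5) and Markov's inequality, (T2) fails at level $\delta$ with probability at most $C_{d,T}K_2^{-1}s_q(\delta)^{-1/2}$.

The ratio $s_q$ at least doubles when $\delta$ doubles, and only levels with $s_q\ge1$ are tested. The failure probabilities are therefore bounded by a geometric series. For any $T$, we can choose $K_2$ to make their sum at most $\alpha/2$.

The rest of the proof is deterministic. Let $p$ and $q$ both be accepted, with $x\in D_p$ and $s_p(1)\ge\Lambda$.

**Step 1: the coarsest scale.** We claim that there is $\Lambda_1=\Lambda_1(d,K_2)\ge1$ such that $s_p(1)\ge\Lambda_1$ implies $x\in D_q$ and
$$\Big(1+\max_{y\in W_p(1)}\|y\|_q\Big)\,m_p(1)\le CK_1\,m_q(1).\tag{7}$$

Take coordinates with $x=0$ and $2I\subset W_p(1)\subset2dI$. Then $P(B)\ge c\,m_p(1)|B|$ for Borel sets $B\subset I$. By (T2) for $p$, every $R\in\mathcal S$ inside $I$ satisfies
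$$P_n(R)\ge m_p(1)\big(c|R|-K_2\Lambda_1^{-1/2}\big).\tag{8}$$
Taking $R=I\cap H_q$ and $\Lambda_1$ large gives $P_n(H_q)>0$. Since $q$ is accepted, $x\in D_q$.

Let $\tau=\max_I\|\cdot\|_q$, attained at $z$. Choose a linear function $u$ with $|u|\le\|\cdot\|_q$ and $u(z)=\tau$. On $(3z+I)/4\subset I$ we have $u\ge\tau/2$. By symmetry, the set
$$B=I\cap H_q\cap\{|u|\ge\tau/2\}$$
has volume at least $4^{-d}|I|$. It is a disjoint union of two members of $\mathcal S$. So (8) gives $P_n(B)\ge c'm_p(1)$ for large $\Lambda_1$, with $c'$ depending only on $d$. Now (T1) for $q$ gives $(1+\tau/2)c'm_p(1)\le K_1m_q(1)$. This proves (7).

By (7), $s_q(1)\ge\Lambda/\sqrt{CK_1}$, which is at least $\Lambda_1$ for large $\Lambda$. So (7) also holds with $p$ and $q$ exchanged. The two inequalities bound both maxima and the ratio of the masses. Together with (5), they give
$$W_p(1)\subset T_1W_q(1),\qquad W_q(1)\subset T_1W_p(1),\qquad T_1^{-1}\le q(x)/p(x)\le T_1.\tag{9}$$
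The constant $T_1$ depends only on $d$ and $K_1$, and not on $T$ or $K_2$. Fix a power of two $\delta_0\le c_0$ and set
$$T=\max\{T_1/\delta_0,\ 2C_0\}.$$

**Step 2: induction over scales.** Consider the statement
$$W_p(\delta)\subset TW_q(\delta)\quad\text{and}\quad W_q(\delta)\subset TW_p(\delta).\tag{10}$$
By (3) and (9), it holds at $\delta=\delta_0$. Suppose that it holds at a power of two $\delta\le\delta_0$ with $s_p(\delta)\ge\Lambda$.

By (5), (9) and (10), the masses $m_p(\delta)$ and $m_q(\delta)$ agree up to the factor $M=e^2T_1T^d$. Thus $s_q(\delta)\ge\Lambda/\sqrt M\ge1$ for large $\Lambda$. Any $R\in\mathcal S$ inside $x+W_p(\delta)$ or inside $x+W_q(\delta)$ is therefore covered by (T2) for both densities. For large $\Lambda$ this gives
$$|P(R)-Q(R)|\le K_2\delta\Big(\frac{m_p(\delta)}{\sqrt{s_p(\delta)}}+\frac{m_q(\delta)}{\sqrt{s_q(\delta)}}\Big)\le\delta\min\{m_p(\delta),m_q(\delta)\}.$$
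Apply Lemma 5 with $\eta=\delta$. It yields $|\log(q(x)/p(x))|\le C_0\delta$ and
$$W_p(\delta/2)\subset W_p(\delta)\subset C_0W_q(\delta)\subset2C_0W_q(\delta/2).$$
The same holds with $p$ and $q$ exchanged. So (10) holds at $\delta/2$ with the same $T$.

**Conclusion.** Let the true density $p$ be accepted, and write $\delta_n=\delta_n(p,x)$. If $\Lambda\delta_n>\delta_0$, the claim follows from $\rho\le1$.

Otherwise let $\delta_*$ be the smallest power of two that is at least $\Lambda\delta_n$. Then $\delta_*\le\delta_0$, and $s_p(\delta)\ge\Lambda$ for all $\delta\ge\delta_*$. The induction reaches $\delta_*$, so every accepted $q$ satisfies $|\log(q(x)/p(x))|\le2C_0\Lambda\delta_n$. Hence $\rho(x)\le4C_0\Lambda\delta_n$. ∎

## 7. Lower bounds

### 7.1 Proof of Theorem 2(b)

Let $\delta=\delta_n(p,x)$ and $t=m_p(x,\delta)$, so that $n\delta^2t\le1$. We show that for all $\theta\in(0,c]$ there is $q\in\mathcal L$ with
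$$|\log(q(x)/p(x))|\ge\theta\delta/2,\qquad n\,d_H^2(p,q)\le C\theta^2.\tag{11}$$
We take $q\propto pe^{-a}$ with $a\ge0$. By (2), $d_H^2(p,q)\le\int a^2dP$.

Suppose first that $t\le t_0$, for a small $t_0=t_0(d)$. Take $a=\theta\psi$, with $\psi$ from Lemma 7(a). The normalizing integral is at least $1-C\theta\delta t\ge1-\theta\delta/4$. Hence $q(x)\le p(x)e^{-\theta\delta/2}$. Also $n\int a^2dP\le C\theta^2$.

Suppose next that $t>t_0$, so that $n\delta^2\le1/t_0$. Take $a=\theta\delta g$, where $g(z)=|z_1-x_1|\big/\int|v_1-x_1|\,dP(v)$. By (F3), $\int g^2dP\le C$. For small $\theta$, the normalizing integral is at most $1-\theta\delta+C\theta^2\delta^2\le1-\theta\delta/2$. As $a(x)=0$, we get $q(x)\ge p(x)e^{\theta\delta/2}$. Again $n\int a^2dP\le C\theta^2$. This proves (11).

Choose $\theta$ so that $\mathrm{TV}(P^n,Q^n)\le\varepsilon$. Under $p$, an honest interval contains both $p(x)$ and $q(x)$ with probability at least $1-2\alpha-\varepsilon$. On that event $\rho(x)\ge1-e^{-\theta\delta/2}\ge\theta\delta/4$. ∎

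### 7.2 Proof of Theorem 1(b)

Hiding a single cap would show only that the band is wide somewhere. We hide many caps at once. The band must cover all of them, and this forces it to be wide at most points.

Write $\Delta(x)=\Delta_n(p,x)$ and $t(x)=m_p(x,\Delta(x))$. Let $\|\cdot\|_x$ be the norm with unit ball $W_p(x,\Delta(x))$. Partition $D_p$ into the Borel sets
$$B_j=\{x:2^{-j}<t(x)\le2^{1-j}\},\qquad j\ge1 .$$
By (4), on $B_j$ we have $n\Delta^2t\le2j$, and $\Delta$ varies by at most a factor $2$.

Let $\theta=\theta(d)\in(0,1)$ be a small constant, fixed in Step 1. Call $x$ *high* if
$$L(x)>p(x)e^{-\theta\Delta(x)/2}.$$

**Claim.** There is $j_0=j_0(d,\varepsilon)$ such that, if $j\ge j_0$ and $P(B_j)\ge2^{-j/2}$, then
$$\mathbb P_p(X_0\text{ is high}\mid X_0\in B_j)\le\alpha+2\varepsilon .$$

The claim implies the theorem, as follows. If $X_0$ is not high and $U(X_0)\ge p(X_0)$, then $\rho(X_0)\ge\theta\Delta(X_0)/4$. On the sets $B_j$ covered by the claim, this fails with conditional probability at most $2\alpha+2\varepsilon$. After enlarging $j_0$, the other sets with $j\ge j_0$ have total probability at most $\varepsilon$. For $j<j_0$, (4) gives $\Delta_n\le\sqrt{2j_0}\,\delta_n$, and Theorem 2(b) applies at each point. The total failure probability is at most $2\alpha+3\varepsilon$, and $\varepsilon$ was arbitrary.

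We now prove the claim. Below, $o(1)$ denotes a quantity bounded in absolute value by a function of $(d,\varepsilon,j)$ that tends to $0$ as $j\to\infty$. In particular it is uniform in $n$, $p$ and the band.

**Step 1: nearly orthogonal caps.** Put
$$M=2^{j/(4d)},\qquad N=\lfloor2^{j/(40d)}\rfloor .$$
Draw $x_1,\dots,x_N$ independently from $P(\cdot\mid B_j)$, independently of the data. Call a pair $x,x'$ *separated* if $\|x'-x\|_x\ge M$ or $\|x-x'\|_{x'}\ge M$. For $x\in B_j$, (5) gives
$$P\{x':p(x')\le p(x),\ \|x'-x\|_x<M\}\le eM^d2^{1-j}.$$
By symmetry, a given pair fails to be separated with probability at most $4eM^d2^{-j}/P(B_j)\le4e\,2^{-j/4}$. Hence all pairs are separated with probability $1-o(1)$. Fix such a configuration.

Let $\psi_i$ be the cap of Lemma 7(a) at $x_i$ with height $\Delta(x_i)$. Put
$$a_i=\theta\psi_i,\quad b_i=1-e^{-a_i},\quad\beta_i=\int b_i\,dP,\quad\beta=\sum_i\beta_i,\quad\Gamma_{il}=n\int a_ia_l\,dP .$$
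By (5), (6) and Lemma 8, we have $\Gamma_{ii}\le C\theta^2j$, and $\Gamma_{il}\le CjM^{-1/4}$ for $i\ne l$. Also $\beta_i\le C\theta\Delta(x_i)2^{-j}$. Note that $N^2M^{-1/4}\le2^{-j/(80d)}$. So we can fix $\theta=\theta(d)$ such that, for large $j$,
$$\Gamma_{ii}\le\frac{\log N}{20},\qquad\sum_{i\ne l}\Gamma_{il}=o(1),\qquad n\beta^2=o(1),\qquad\beta\le\frac\theta4\min_i\Delta(x_i).\tag{12}$$

**Step 2: using honesty.** For $J\subset\{1,\dots,N\}$ let $q_J\propto p\min_{i\in J}(1-b_i)$, with $q_\emptyset=p$. Then $q_J\in\mathcal L$. Its normalizing integral is at least $1-\beta$. By (12), $q_J(x_i)\le p(x_i)e^{-\theta\Delta(x_i)/2}$ for $i\in J$. Honesty therefore gives
$$Q_J^n(E_J)\ge1-\alpha,\qquad E_J=\{\text{no }x_i\text{ with }i\in J\text{ is high}\}.$$

We compare $q_J$ with $\tilde q_J\propto p\prod_{i\in J}(1-b_i)$, which need not be log-concave. At a given point, let $i_*\in J$ maximize $b_i$. Then
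$$\Big(\sqrt{1-b_{i_*}}-\prod_{i\in J}\sqrt{1-b_i}\Big)^2\le\Big(\sum_{i\in J\setminus\{i_*\}}b_i\Big)^2\le\sum_{i\ne l}b_ib_l .$$
The last step uses $b_i^2\le b_ib_{i_*}$. Since $b_i\le a_i$, (2) and (12) give $\mathrm{TV}(Q_J^n,\tilde Q_J^n)=o(1)$, uniformly in $J$.

Define the likelihood ratio of a single cap by
$$Z_i=\prod_{r=1}^n\frac{1-b_i(X_r)}{1-\beta_i}.$$
The density of $\tilde Q_J^n$ with respect to $P^n$ is $\zeta_J^{-n}\prod_{i\in J}Z_i$, where
$$\zeta_J=\frac{\int\prod_{i\in J}(1-b_i)\,dP}{\prod_{i\in J}(1-\beta_i)} .$$
For $u_i\in[0,1]$ we have the elementary inequalities
$$1-\sum u_i\le\prod(1-u_i)\le\min\Big\{1-\sum u_i+\sum_{i<l}u_iu_l,\ \frac1{1+\sum u_i}\Big\}.$$
They give $1-\beta^2\le\zeta_J\le1+n^{-1}\sum_{i\ne l}\Gamma_{il}$. So $\zeta_J^n=1+o(1)$. With all expectations taken under $P^n$, we conclude that, uniformly in $J$,
$$\mathbb E\prod_{i\in J}Z_i=1+o(1),\qquad\mathbb E\Big[1_{E_J}\prod_{i\in J}Z_i\Big]\ge1-\alpha-o(1).$$

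Average over a random set $J$ that contains each index independently with probability $\gamma=N^{-2/3}$. Put
$$Z=\prod_{i=1}^N(1-\gamma+\gamma Z_i),\qquad Y=\sum_{i:\ x_i\text{ high}}Z_i .$$
The average of $\prod_{i\in J}Z_i$ is $Z$. The average of $1_{E_J}\prod_{i\in J}Z_i$ is
$$Z\prod_{i:\ x_i\text{ high}}\frac{1-\gamma}{1-\gamma+\gamma Z_i}\le\frac Z{1+\gamma Y}.$$
Therefore
$$\mathbb EZ=1+o(1),\qquad\mathbb E\frac Z{1+\gamma Y}\ge1-\alpha-o(1).\tag{13}$$

**Step 3: the mixture cannot be detected.** We have $\mathbb EZ_i=1$ and
$$\mathbb EZ_iZ_l=\Big(1+\frac{\int b_ib_l\,dP-\beta_i\beta_l}{(1-\beta_i)(1-\beta_l)}\Big)^n\le e^{4\Gamma_{il}} .$$
Let $u_i=\gamma(Z_i-1)$, so that $u_i\ge-1/2$ for large $j$. By (12),
$$\mathbb E\sum u_i^2\le\gamma^2N^{6/5}=N^{-2/15},\qquad\mathbb E\Big(\sum u_i\Big)^2=o(1).$$
Since $|\log Z-\sum u_i|\le\sum u_i^2$, we get $\mathbb E|\log Z|=o(1)$. Then
$$\mathbb E|Z-1|=\mathbb EZ-1+2\,\mathbb E(1-Z)_+=o(1),$$
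and (13) becomes
$$\mathbb E\frac1{1+\gamma Y}\ge1-\alpha-o(1).\tag{14}$$

**Step 4: counting high points.** The variable $\log Z_i$ has mean at least $n\int(b_i-a_i)\,dP\ge-\Gamma_{ii}/2$. Its variance is at most $\Gamma_{ii}$. By (12) and Chebyshev's inequality,
$$\mathbb P_p(Z_i<N^{-1/6})\le C/\log N=o(1).$$
So with probability $1-o(1)$, fewer than $\varepsilon N/2$ indices have $Z_i<N^{-1/6}$. If in addition at least $\varepsilon N$ of the points are high, then $\gamma Y\ge\varepsilon N^{1/6}/2$, which tends to infinity. By (14), the probability that at least $\varepsilon N$ points are high is at most $\alpha+o(1)$.

The expected fraction of high points is thus at most $\alpha+\varepsilon+o(1)$. Averaging over $x_1,\dots,x_N$ proves the claim. ∎

## 8. The dichotomy

### Proof of Theorem 3(a)

By zoom invariance and (H), every $p$ in the model satisfies
$$|p(x)-\pi(x)|\le Ah^{-d}\sup_{R\subset x+hI}\Big|\int_R(p-\pi)\Big|\tag{15}$$
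whenever $x+hI\subset I$ and $\deg\pi\le k$. Here $R$ ranges over axis-parallel boxes. The proof uses nothing else about $p$.

Let $\kappa=C_{d,\alpha}\sqrt{\lambda_n}$ be the bound in (F6), and work on the event described there. For every box $R\subset x+hI$,
$$|P_n(R)-P(R)|\le\nu:=\kappa\big(2\sqrt{P_n(x+hI)}+\kappa\big)\le2\kappa\sqrt{P(x+hI)}+3\kappa^2 .$$
By (15), $p(x)$ lies in the interval
$$\pi(x)\pm Ah^{-d}\Big(\sup_{R\subset x+hI}\Big|P_n(R)-\int_R\pi\Big|+\nu\Big).$$
Its length is at most $2Ah^{-d}(\int_{x+hI}|p-\pi|+2\nu)$. Define the band at $x$ as the intersection of $[0,\infty)$ with these intervals over all $h$ and $\pi$, or as $\{0\}$ if that intersection is empty. It covers $p$ and satisfies (1). ∎

### Proof of Theorem 3(b)

For each $j$ choose $f_j\in\mathcal F$ with $|f_j(0)|>j[f_j]$. We first rescale to obtain a uniform bound. Let $\omega(x)=1-\|x\|_\infty$ and
$$M_j=\sup_I\omega^d|f_j|\in[\,|f_j(0)|,\infty).$$
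Choose $x_j$ with $\omega(x_j)^d|f_j(x_j)|\ge M_j/2$. Put $h_j=\omega(x_j)/2$ and
$$g_j(y)=h_j^df_j(x_j+h_jy)/M_j .$$
Then $g_j\in\mathcal F$. Since $\omega\ge h_j$ on $x_j+h_jI$,
$$|g_j|\le1,\qquad|g_j(0)|\ge2^{-d-1},\qquad[g_j]\le[f_j]/M_j<1/j .$$

Let $\bar g_j$ be the average of $g_j$ over $I$, so that $\bar g_j\to0$. The functions
$$p_j=2^{-d}\big(1+(g_j-\bar g_j)/2\big)$$
are uniformly bounded densities in the model. So is $p_0=2^{-d}$. For large $j$ we have $|p_j(0)-p_0(0)|\ge2^{-2d-3}$. Pass to a subsequence on which the difference has a fixed sign. We treat the positive sign; the negative sign is symmetric.

Fix $n$. The probability of every box under $p_j$ converges to its probability under $p_0$. Hence $\mathbb P_{p_j}(E)\to\mathbb P_{p_0}(E)$ for finite unions $E$ of boxes in $I^n$. The joint densities are uniformly bounded, so the convergence extends to all Borel sets $E$.

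Take $E=\{U(0)\ge p_0(0)+2^{-2d-3}\}$. Honesty at $p_j$ gives $\mathbb P_{p_0}(E)\ge1-\alpha$. Honesty at $p_0$ gives $\mathbb P_{p_0}\{L(0)\le p_0(0)\}\ge1-\alpha$. Intersect the two events. ∎

### Proof of Corollary 4

Let $K$ be the kernel of [22]. It has order $k$, bounded variation, and support in $[-1,1]$. Write $K_g=g^{-1}K(\cdot/g)$.

Assumption 3.1 and Lemma 4.4 of [22] provide constants $h_0>0$ and $b\ge1$ with the following property. For every admissible $p$, every $x\in[0,1]$ and every $h\le h_0$, there are $u\in(h/4,h]$ and $\beta\in[\beta_*,\infty]$ such that, with $g_0=u/8$,
$$\sup_{|z-x|<u-g_0}|K_{g_0}*p-p|(z)\ge\frac{g_0^\beta}{\log n},\qquad\sup_{|z-x|<u-g_0}|K_g*p-p|(z)\le bg^\beta\quad(0<g\le g_0).$$
Here $g^\infty=0$. It suffices to verify (15) for these pairs $(x,h)$.

Let $f=p-\pi$, and let $S$ be the supremum in (15). Since $K$ reproduces $\pi$, we have $K_g*f-f=K_g*p-p$. Integration by parts gives $|K_g*f(z)|\le vS/g$ for $|z-x|<u-g_0$ and $g\le g_0$, where $v$ is the total variation of $K$ on $\mathbb R$.

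If $\beta=\infty$, then $|f(x)|=|K_{g_0}*f(x)|\le32vS/h$.

Otherwise take $g=g_0(2b\log n)^{-1/\beta}$. Then
$$2bg^\beta=\frac{g_0^\beta}{\log n}\le\sup|K_{g_0}*f|+\sup|K_g*f|+\sup|K_g*f-f|\le\frac{2vS}g+bg^\beta .$$
Hence $bg^\beta\le2vS/g$, and
$$|f(x)|\le\frac{vS}g+bg^\beta\le\frac{3vS}g\le96\,v\,(2b\log n)^{1/\beta_*}\frac Sh .$$
This is (15) with $A=C(\log n)^{1/\beta_*}$. ∎
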